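\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{conj}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\kb}{{\bar k}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\AJ}{\mathrm{AJ}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathbb L}
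\newcommand{\TT}{\mathbb T}
\newcommand{\pf}{\mathsf f}
\newcommand{\Mc}{\mathrm M_c}

\title{The Beilinson--Bloch conjecture in analytic rank one for Hermitian shtukas of rank $2h$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $K/F$ be the constant quadratic extension of a global function field. Hermitian shtukas of rank $2h$ with one leg are parametrized by an analogue over $K$ of a unitary Shimura variety of dimension $2h-1$. For proper varieties of this kind with certain tame levels, we show that the central derivative of the standard $L$-series, regarded as a Hecke correspondence, annihilates the kernel and the cokernel of the Abel--Jacobi map in codimension $h$. We deduce the Beilinson--Bloch conjecture for the $\Pi$-part of the Chow group, for every $h$ and every cuspidal $\Pi$ whose $L$-function has a simple central zero. Cycles are taken modulo rational equivalence.
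\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Motivation}
The linear Arithmetic Fundamental Lemma equates an intersection number on the Lubin--Tate space of height $2h$ with the derivative of an orbital integral. Q.~Li proved it for $\GL_4$ and the unit Hecke function in \cite{Li}. The lemma is a local step towards a Gross--Zagier formula on varieties of dimension $2h-1$. Such a formula is in turn a step towards the Beilinson--Bloch conjecture in analytic rank one: a simple central zero should account for exactly one cycle of codimension $h$ modulo rational equivalence. A height formula gives only a lower bound for the Chow group. Euler systems bound Selmer groups from above, but for $h>1$ they do not control the kernel of the Abel--Jacobi map.

We prove both bounds, for every $h$, for a family of unitary modular varieties over function fields. The proof uses neither a fundamental lemma nor a comparison of trace formulae.

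\subsection{The Beilinson--Bloch conjecture for Hermitian shtukas}\label{setup}
Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $k=\mathbb F_q$, with function field $F$. Put $k'=\mathbb F_{q^2}$, $K=k'F$ and $m=2h$. Fix a prime $\ell\nmid q$ and an isomorphism $\Ql\cong\mathbb C$. Chow groups, cohomology and motives have coefficients in $\Ql$. Stacks are over $\kb$ unless we say otherwise.

Choose a nonempty finite Galois-stable set $S_1\subset X(\kb)$ and a disjoint set $S_2\subset X(k)$ of odd cardinality. Put $S=S_1\cup S_2$, $U=X\setminus S$ and
$$N=m(2g-2+|S_1|)+|S_2|.$$
This integer is odd, and we assume that it is positive. Let $\mathcal X\to X$ be the root stack of order $m$ along $S_1$ and of order $2$ along $S_2$. We consider vector bundles $E$ of rank $m$ on $\mathcal X$ of the following type.
\begin{itemize}
\item At a point of $S_1$, the fiber is the regular representation of $\mu_m$.
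\item At a point of $S_2$, the fiber is the sum of $m-1$ trivial characters of $\mu_2$ and one nontrivial character.
\end{itemize}
Denote the eigenlines at $S_1$ and the nontrivial eigenlines at $S_2$ by $E_a$, $a\in A$. Thus $|A|=m|S_1|+|S_2|$. Fix an integer $e$ prime to $q$. Let $B$ be the stack of such bundles together with lines $\rho_a$ and isomorphisms $\rho_a^{e}\cong E_a$.

Fix a line bundle $L$ on $\mathcal X_\kb$ on which the stabilizers at $S_2$ act trivially, and put
$$\phi(E)=(\Fr^*E)^\vee\otimes L,$$
where $\Fr$ is the $q$-Frobenius of the base. There are a permutation $\phi$ of $A$ and isomorphisms $(\phi E)_{\phi a}\cong E_a^{-q}$, which we fix. With the roots $\rho_a^{-q}$ we obtain a morphism $\phi:B\to B$. Finally, choose characters
\begin{equation}\label{chi}
\chi_a:\mu_e\to\Ql^\times,\qquad \chi_a\neq1,\qquad \chi_a=\chi_{\phi a}^{-q}\qquad(a\in A).
\end{equation}
They exist when $e$ is sufficiently divisible. Let $\chi=\prod\chi_a$, a character of $\Lambda=\mu_e^A$.

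\begin{defi}
A modification $E\to E'$ of degree $d$ is an injection $f:E\to E'$ with $\deg E'-\deg E=d$, together with maps $r_a:\rho_a\to\rho'_a$ such that $r_a^e$ is the induced map $f_a:E_a\to E'_a$. A Hermitian shtuka is an object $E$ of $B$ with a modification $E\to\phi E$ of degree one. Their moduli stack is denoted by $M$.
\end{defi}

The stack $M$ is a smooth Deligne--Mumford stack of dimension $2h$. The zero of $\det f$ defines the leg $\pi:M\to X$. The group $\Lambda$ acts by scaling the $r_a$, and a superscript $\chi$ denotes the $\chi$-part. The map $\Phi=\phi^2$ acts on $M$ and preserves $\chi$-parts. For the conjecture we impose the following condition.
\begin{itemize}
\item[$(*)$] $M$ is proper.
\end{itemize}
It holds when the underlying unitary group comes from a division algebra at two places of degree two; see Proposition \ref{proper}. This gives examples for all $h$ and $q$. Under $(*)$, the map $\Phi$ is the Frobenius of a model over $k'$, whose generic fiber $M_K$ has dimension $2h-1$.

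The arithmetic-geometric side of the conjecture is $\CH^h(M_K)^\chi$. For the analytic side, put $H=H^{2h-1}(M_{\bar K},\Ql(h))^\chi$. Let $j_*H$ be its middle extension to $X$ and let $\Sel(H)=H^1(X_{k'},j_*H)$. All classes in $\CH^h(M_K)^\chi$ are homologically trivial, and there is an Abel--Jacobi map
$$\AJ:\CH^h(M_K)^\chi\longrightarrow\Sel(H).$$
The spherical Hecke algebra $\TT$ of the unitary group outside $S$ acts on both sides. Let $\Pi$ be a unitary cuspidal representation of $\GL_{2h}(\mathbb A_K)$ which, outside $S$, is the unramified base change of a character of $\TT$. A subscript $\Pi$ denotes the subspace of vectors killed by a power of the kernel $\mathfrak m_\Pi$ of this character.

\begin{conj}[Beilinson--Bloch]\label{BB}
Assume $(*)$. The map $\AJ:\CH^h(M_K)^\chi_\Pi\to\Sel(H_\Pi)$ is bijective, and
$$\dim\CH^h(M_K)^\chi_\Pi=\operatorname{ord}_{s=0}L(H_\Pi,s).$$
\end{conj}

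\subsection{Main results of the paper}

\begin{thm}\label{main}
Conjecture \ref{BB} holds for every $h$ and every $\Pi$ with $\operatorname{ord}_{s=1/2}L(s,\Pi)\leq1$.
\end{thm}

One expects $H_\Pi$ to be, up to semisimplification and twist, a multiple of the $2h$-dimensional Galois representation attached to $\Pi$. For a simple zero, the theorem then says that each copy contributes exactly one cycle. We neither prove nor use this description of $H_\Pi$.

Theorem \ref{main} follows from an identity of motives, which needs neither $(*)$ nor a hypothesis on the order of vanishing. Let $\mathbf M=\Mc(M)^\chi(h)[2h]$, where $\Mc$ is the cohomological motive with compact support, and let $u=q^{-m}\Phi^*\in\End(\mathbf M)$. Let $\LL^S(t)\in\TT[[t]]$ be the standard Euler product outside $S$. Its value at $\Pi$ is $L^S(s,\Pi)$, with $t=q^{1-2s}$.

\begin{thm}\label{motivic}
There are a vector space $\mathcal A$, a commutative algebra $\mathcal B$ acting on $\mathcal A$ and on $\mathbf M$ and commuting with $u$, a polynomial $\LL(t)\in\mathcal B[t]$ of degree $N$, and $\mathcal B$-linear morphisms
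$$\alpha:\mathcal A\otimes\one\to\mathbf M,\qquad\beta:\mathbf M\to\mathcal A\otimes\one$$
with the following properties.
\begin{enumerate}
\item We have $\LL(1)=0$. Write $t^N\LL(1/t)=(t-1)P_0(t)$ and $R=P_0(1)=-\LL'(1)$. Then
\begin{equation}\label{key}
u\alpha=\alpha,\qquad\beta\alpha=R,\qquad\alpha\beta=P_0(u).
\end{equation}
\item On the generic fiber, the coefficients of $\LL(t)$ act through a commutative algebra $\TT^+$ of Hecke correspondences containing the image of $\TT$. There is a polynomial $D(t)\in\TT^+[t]$ with $\LL(t)D(t)=\LL^S(t)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{kill}
Under $(*)$, the Hecke correspondence $\LL'(1)$ annihilates the kernel and the cokernel of $\AJ:\CH^h(M_K)^\chi\to\Sel(H)$.
\end{cor}

The identity $\beta\alpha=R$ has the shape of the Gross--Zagier formula \cite{GZ}. The identity $\alpha\beta=P_0(u)$ is a decomposition of a correspondence into products of cycles, and it takes the place of Kolyvagin's argument \cite{Kol}.

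For unitary Shimura varieties over number fields, Li and Liu \cite{LL} deduce the nonvanishing of Chow groups from a simple zero, and Liu, Tian, Xiao, Zhang and Zhu \cite{LTXZZ} bound Selmer groups. Over function fields, cycles on shtukas are related to derivatives of $L$-functions and Eisenstein series in \cite{YZ,FYZ,LW}. These works do not bound Chow groups in higher codimension from above. Upper bounds in positive characteristic are known for certain varieties of abelian type \cite{Kahn} and in the cases treated by Broe \cite{Broe}. Our result is limited to function fields, to the constant quadratic extension, and to the levels of \S\ref{setup}.

Here is the method. We regard the Hecke correspondence with a moving leg as a single object $V$ of a tensor category of motivic kernels on $B\times B$. It behaves like $H^1(X,\sigma)$ for a local system $\sigma$ of rank $m$. Poisson summation shows that $V$ has rank $N$, and that the shtukas attached to $\det V$ have a Tate motive. The partial Frobenius is a nondegenerate bilinear form on $V$. Since $N$ is odd, the Pfaffians of its skew part define a map $\det V\to V$. This map is $\alpha$, and \eqref{key} becomes the formula for the adjugate of a skew matrix.

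Several ingredients come from earlier work. The Poisson summation is a geometric form of the functional equation of Godement and Jacquet \cite{GJ}, and the exterior powers of $V$ are averaging functors in the sense of \cite{FGV}. Deligne \cite{Del} computed determinants of cohomology in rank one by symmetric powers of the curve, and Schoen \cite{Sch} constructed algebraic cycles in that way. Anderson \cite{And} realized an abelian $L$-series as a relation among correspondences. The calculus of creation, partial Frobenius and annihilation, and its relation with Hecke operators, are due to V.~Lafforgue \cite{Laf}. Liu and Wang \cite{LW} obtain derivatives of $L$-functions from the linear algebra of $H^1(X,\sigma)$, and Feng and Khan \cite{FK} obtain relations in Chow groups of shtukas from motivic Fourier analysis.

Section \ref{shtukas} collects the geometry of $M$. Section \ref{tensor} constructs the tensor category, and Section \ref{det} computes $\det V$. Section \ref{geom} proves part (1) of Theorem \ref{motivic}. Section \ref{analytic} proves part (2) and Theorem \ref{main}. A reader who grants Proposition \ref{category} and Theorem \ref{determinant} can go directly to Section \ref{geom}.

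\section{Hermitian shtukas}\label{shtukas}
This section has three parts. We describe the stacks of modifications, give a criterion for $(*)$, and compare $M$ with its generic fiber.

\subsection{Modifications}
Let $\Hk^d\to B\times B$ be the stack of modifications of degree $d$. A superscript $\circ$ always denotes the open locus where all the maps $r_a$ are nonzero. The locus $r_a=0$ is fixed pointwise by the $a$-th factor of $\Lambda$, and $\chi_a\neq1$. By stratification we get the following principle.
\begin{equation}\label{clean}
\text{The complement of the locus $\circ$ contributes nothing to $\chi$-parts.}
\end{equation}
This applies to motives, Borel--Moore homology and cohomology.

Let $\mathcal X^\flat$ be the root stack along $S_1$ only. A bundle $E$ amounts to a pair $E^0\subset E^1$ of bundles on $\mathcal X^\flat$, whose quotient has length one at each point of $S_2$. That quotient is the line $E_a$. A modification lies in the locus $\circ$ exactly when it is an isomorphism at $S_1$ and
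\begin{equation}\label{open}
E^0=E^1\cap E'^{\,0},\qquad E'^{\,1}=E^1+E'^{\,0}.
\end{equation}
Hence the fiber of $\Hk^{d,\circ}$ over $E$ is open in the usual smooth scheme of upper modifications of $E^0$ of length $d$.

\begin{lem}\label{smooth}
Both projections $\Hk^1\to B$ are smooth and proper of relative dimension $m$, with Deligne--Mumford fibers. The stack $M$ is a smooth Deligne--Mumford stack of dimension $m$, and $\pi$ is smooth over $U$. The fiber of $\pi$ at $p\in S_2$ is $D_p+eD'_p$, where $D_p$ is smooth and $D'_p$ is the divisor $r_a=0$ at $p$.
\end{lem}
\begin{proof}
Duality exchanges the projections, so we fix $E'$. First forget the roots. The fiber is then a projective Quot scheme. Its tangent space $\Hom(E,E'/E)$ has dimension $m$, and its obstruction space vanishes. Suppose that $f_a=0$ for $a\in A'\subset A$. Then $E'/E$ surjects onto $\bigoplus_{A'}E'_a$, so the tangent space surjects onto $\bigoplus_{A'}\Hom(E_a,E'_a)$. Thus the divisors $f_a=0$ are smooth and cross normally. Adding the roots gives the root stack along these divisors, which is smooth and proper.

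Over $U$, the fiber over $E$ is the projective bundle of $E^0$. Near $p\in S_2$ and without roots, it is the blow-up of this projective bundle at the point $E^1$, and $f_a=0$ is the exceptional divisor. The assertions about $M$ follow in the usual way: $\phi$ has zero differential, so its graph is transverse to every correspondence that is smooth over $B$.
\end{proof}

We have $\Phi E=\Fr^{2*}E\otimes J$ with $J=L\otimes\Fr^*L^{-1}$. Line bundles of degree zero on $\mathcal X_\kb$ have finite order. Hence a power of $\Phi$ is the Frobenius of a model of $M$ over a finite field. Under $(*)$, Galois descent gives a model over $k'$ of the coarse space, with Frobenius $\Phi$. Its Chow group in codimension $h$ is $\CH^h(M)^{u=1}$.

\subsection{Properness}
Let $l_p\in\mathbb Z/m$ be the weight of $L$ at $p\in S_1$. The following argument is that of Lau \cite{Lau}; see also \cite{CKP}.

\begin{prop}\label{proper}
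Suppose that $S_1$ contains two Galois orbits $\{p,p'\}$ of length two, for each of which $l_p-l_{p'}$ is prime to $m$. Then $M$ is proper.
\end{prop}
\begin{proof}
Let $G$ be a vector bundle of rank $0<i<m$ on $\mathcal X$ over an algebraically closed field, and let $x$ be a point of $X$. We claim that there is no nonzero map
\begin{equation}\label{nomap}
\det(\Phi G)\longrightarrow(\det G)(x).
\end{equation}
Its divisor would be effective of degree one. At the two points of each given orbit, its orders would be congruent modulo $\mathbb Z$ to $i(l_p-l_{p'})/m$ and to the negative of this number. They are nonintegers with an integral sum, so each orbit contributes at least one to the degree. This proves the claim.

For a shtuka with leg $x$, put $\tau=f^{-1}\circ\phi(f):\Phi E\dashrightarrow E$. By Cramer's rule, $\wedge^i\tau$ maps $\wedge^i\Phi E$ into $(\wedge^iE)(x)$. If two consecutive Harder--Narasimhan slopes of $E$ differed by more than one, $\tau$ would preserve the corresponding subbundle and give a map \eqref{nomap}. The degree of $E$ is fixed, so $M$ is of finite type.

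Now take a shtuka over the fraction field of a complete discrete valuation ring. Extensions of $E$ over the ring correspond to lattices at the generic point of the special fiber of the curve. By Drinfeld's lemma on $\varphi$-spaces \cite[Proposition 3.2]{Dri}, after a finite extension there is a $\tau$-stable lattice on which the reduction $\bar\tau$ is not nilpotent. The bound on the poles of $\wedge^i\tau$ persists, because it holds outside codimension two. If $\bar\tau$ were not generically bijective, its stable image would give a map \eqref{nomap}. So $\tau$ is bijective on the lattice.

There is at most one lattice on which $\tau$ is bijective, because $\tau$ multiplies the relative position of two such lattices by $q^2$. Hence $f$ identifies the lattices of $E$ and $\phi E$, and the shtuka extends uniquely. The roots extend after a further finite extension. This is the valuative criterion.
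\end{proof}

For example, take $X=\mathbb P^1$, one point in $S_2$, and two places $\{p_1,p_1'\}$, $\{p_2,p_2'\}$ of degree two in $S_1$. Let $L=\mathcal O(\frac1mp_1+\frac1mp_2)$. Then $(*)$ holds and $N=2m+1$. In general, bundles with $\deg\phi E=\deg E+1$ exist exactly when $m\deg L\equiv|S_1|\pmod2$, and this holds in the example.

\subsection{The generic fiber}\label{generic}
\begin{lem}\label{vertical}
Assume $(*)$. Then $H^{2h}(M,\Ql(h))^\chi=H^1(X_\kb,j_*H)$. The groups $H^0$ and $H^2$ of $X_\kb$ with coefficients in $j_*H^i(M_{\bar K})^\chi$ vanish for all $i$. A cycle supported on a fiber of $\pi$ has zero class in $H^*(M)^\chi$.
\end{lem}
\begin{proof}
By the decomposition theorem \cite{BBD}, the complex $\mathcal P=(R\pi_*\Ql)^\chi$ is a sum of shifts of skyscrapers on $S$ and of middle extensions of semisimple local systems on $U$. By \eqref{clean}, its stalks at $S_1$ vanish. Since $S_1$ is nonempty, the local systems have no invariants and no coinvariants. This gives the vanishing of $H^0$ and $H^2$.

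Let $i$ be the inclusion of $p\in S_2$. A skyscraper at $p$ would make $i^!\mathcal P\to i^*\mathcal P$ nonzero. By Lemma \ref{smooth} and \eqref{clean}, this map is multiplication by $[D_p]|_{D_p}=-e[D_p\cap D'_p]$ on $H^*(D_p)^\chi$. It factors through $H^*(D_p\cap D'_p)^\chi=0$. So there are no skyscrapers, and the first assertion follows. The cohomology of a middle extension with support at a point maps into $H^2$, which proves the last assertion.
\end{proof}

Consequently $\Sel(H)=H^{2h}(M,\Ql(h))^{\chi,u=1}$, and $\AJ$ sends a cycle to the class of any extension to $M$. Moreover $L(H,s)=\det(1-q^{-2s}u\mid H^1(X_\kb,j_*H))$.

Let $\Sigma\supset S$ be a finite Galois-stable set. For shtukas with legs outside $\Sigma$, an \emph{isogeny} $(E,f)\to(E',f')$ is an isomorphism $\gamma:E\to E'$ outside $\Sigma$ with $f=\phi(\gamma)f'\gamma$. Near $\Sigma$ the map $f$ is an isomorphism, so by Lang's theorem it descends the completion of $E$ to a Hermitian lattice. Isogenies correspond to changes of this lattice and of the roots. Those with bounded poles form a proper \'etale correspondence on $\pi^{-1}(X\setminus\Sigma)$. A \emph{Hecke correspondence} is a locally constant function on such a correspondence. The functions of the relative position of lattices at places outside $S$ give the action of $\TT$.

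\section{Tensor structure on Hecke correspondences}\label{tensor}
We use the categories $\DM$ of rational motives on Artin stacks, with their six operations and $\ell$-adic realization \cite{Khan,FK}. They do not change under perfection, after which $\phi$ is an automorphism of $B$. By a \emph{cycle} of dimension $d$ we mean a class in motivic Borel--Moore homology of bidegree $(2d,d)$.

The homotopy category of $\DM(B\times B)$ is monoidal under convolution $\star$. For $Z\to B\times B$, let $[Z]$ be the direct image with compact support of $\one$. Then $[Z]\star[Z']=[Z\times_BZ']$.

Put $\Hk_+=\Hk^1$. Let $\Hk_-$ be its transpose, with the inverse action of $\Lambda$. For a word $w$ in the letters $+,-$, let $\Hk_w$ be the corresponding fiber product. It classifies chains of upward and downward modifications. Define
$$V_\pm=[\Hk_\pm]^\chi(h)[2h],\qquad V=V_+,\qquad V_w=V_{w_1}\star V_{w_2}\star\cdots.$$
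The unit for these objects is $\one_\chi=[\Hk^0]^\chi$. Let $\bar w$ be the word with all signs reversed. The goal of this section is the following statement.

\begin{prop}\label{category}
The $V_w$ are the objects of a rigid symmetric monoidal subcategory $\mathcal O$, generated by a braiding $c$ and by morphisms $\ev_\pm:V_{\pm\mp}\to\one_\chi$ and $\coev_\pm:\one_\chi\to V_{\pm\mp}$ that make $V_+$ and $V_-$ dual. We have
\begin{equation}\label{sign}
\ev_-\circ c=\ev_+,\qquad c\circ\coev_+=\coev_-.
\end{equation}
Identify $\phi^*V_{\bar w}$ with $V_w$ by $q^{-h|w|}$ times the pullback along $\phi:\Hk_w\to\Hk_{\bar w}$. Then $\phi^*$ is a symmetric monoidal functor $\mathcal O\to\mathcal O$ with $\phi^*\ev_\mp=\ev_\pm$.
\end{prop}

\subsection{Closed chains}
Let $Z_{w,w'}\subset\Hk_w\times_{B\times B}\Hk_{w'}$ be the locus where the two chains compose to the same rational map of bundles. It is proper over both factors. A cycle on it of relative dimension $h(|w|+|w'|)$ over $B$ defines a morphism $V_w\to V_{w'}$. Such morphisms compose by refined intersection, as correspondences do. Call a point of $Z_{w,w'}$ \emph{generic} if its legs lie in $U$ and no three of them coincide.

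\begin{lem}\label{gen}
The morphism $V_w\to V_{w'}$ defined by a cycle depends only on the restriction of the cycle to the generic locus.
\end{lem}
\begin{proof}
By \eqref{clean}, applied at every step of both chains, we may restrict to $Z^\circ_{w,w'}$. It is enough to show that its nongeneric part has relative dimension less than $h(|w|+|w'|)$.

Following one chain and then the other backwards gives a closed chain. Stratify by the coincidences among the legs. The relative dimension of a stratum is a sum of local contributions. No leg lies in $S_1$. Consider a point that carries $n$ legs. Half of them are upward and half are downward.

Suppose that the point is in $U$. Convolution on the affine Grassmannian is semismall \cite{Zhu}, so the closed chains at this point form a variety of dimension at most $(m-1)n/2$. Moving the point adds one. The total is at most $hn$, and it is smaller when $n>2$.

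Suppose that the point is in $S_2$. The bundles $E^1$ form a closed chain, which has at most $(m-1)n/2$ parameters. Given this chain, \eqref{open} determines the next $E^0$ at a downward step. At an upward step, the next $E^0$ lies between the previous $E^0$ and the next $E^1$, so it has at most one parameter. Since $B$ is equidimensional, we may count dimensions starting from any vertex of the closed chain. Choose the vertex so that the last step is upward. That step has no parameter, because its end is prescribed. The total is at most $(m-1)n/2+n/2-1<hn$.
\end{proof}

\subsection{Proof of Proposition \ref{category}}
Two modifications at distinct points of $U$ can be made in either order. The closure of the graph of this reordering defines morphisms $s:V_{xy}\to V_{yx}$ for letters $x,y$. The chains that follow a modification and then undo it form a copy of $\Hk_\pm$. Its fundamental class defines $\ev_\pm$ and $\coev_\pm$.

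We need four kinds of relations: $s^2=1$, the braid relation, the compatibility of $\ev$ and $\coev$ with moving a third letter past them, and the triangle identities for duals. By Lemma \ref{gen}, we can check them on the generic locus. There every $s$ that occurs exchanges modifications at distinct points, so the first three relations are equalities of isomorphisms. For a triangle identity, consider chains $E_0\to E_1\leftarrow E_2\to E_3$. The conditions $E_2=E_0$ and $E_3=E_1$ meet transversally along the identity correspondence of $\Hk_+$. The other cases are the same. Hence $s$ is a symmetric braiding, and $V_+$ and $V_-$ are dual.

By Lemma \ref{gen}, $\ev_-\circ s=\epsilon\,\ev_+$ for a locally constant multiplicity $\epsilon$ on $\Hk_+|_U$. To compute it, fix $E$. The chains of types $+-$ and $-+$ that start at $E$ form smooth proper families over $U^2$. On each, let $\xi$ be the first Chern class of the cokernel of the upward step. On the cohomology of fibers, $s$ sends $\xi^{m-1}$ to $\xi^{m-1}$ off the diagonal, and therefore also on the diagonal. The fiber of the cycle $\ev_+$ is a $\mathbb P^{m-1}$ of lines, on which the cokernel is $\mathcal O(-1)$. The fiber of $\ev_-$ is a $\mathbb P^{m-1}$ of hyperplanes, on which the cokernel is $\mathcal O(1)$. Thus $\epsilon=(-1)^{m-1}=-1$.

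Define $c=-s$ on letters. This is again a symmetric braiding, because all generators preserve the parity of the length. It satisfies the first identity in \eqref{sign}. The second follows from the uniqueness of duals.

By \eqref{chi}, $\phi^*$ preserves $\chi$-parts. The map $\phi:Z_{w,w'}\to Z_{\bar w,\bar w'}$ is an isomorphism after perfection, so $\phi^*$ takes morphisms defined by cycles to such morphisms. It preserves $s$ generically, hence everywhere. It has degree $q^m$ on the fibers of $\Hk_\pm\to B$, and our normalization cancels this factor. So $\phi^*\ev_\mp=\ev_\pm$, and the coevaluations correspond by the uniqueness of duals. \qed

\section{Determinant formula}\label{det}
For a kernel $W\in\DM(B\times B)$, let $\Tr(W)\in\DM(\kb)$ be the direct image with compact support of its restriction to the graph of $\phi$. Thus $\Tr(V)=\mathbf M$. Exterior powers are formed with the braiding $c$. This section proves the following theorem.

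\begin{thm}\label{determinant}
We have $\wedge^{N+1}V=0$ and $\dim V=N$. Moreover $\Tr(\wedge^NV)\cong\mathcal A\otimes\one$ for a vector space $\mathcal A$.
\end{thm}

We first identify the exterior powers. Composition of modifications gives a map $\nu:\Hk^\circ_{+\cdots+}\to\Hk^{d,\circ}$. By \eqref{open}, it is the usual map from full flags of upper modifications, restricted to an open subset of the target. It is a proper map between smooth stacks and is generically a Galois cover with group $\mathfrak S_d$. Hence $\nu_*\nu^*=d!$. By Lemma \ref{gen}, $\nu^*\nu_*$ is the sum of all permutations for the braiding $s$. Since $c=-s$, we obtain
\begin{equation}\label{wedge}
\wedge^dV\cong[\Hk^d]^\chi(hd)[2hd].
\end{equation}

\subsection{Gauss sums}
Let $\psi$ be the Artin--Schreier motive on $\mathbb A^1$ attached to a nontrivial character of $k$. For a nontrivial tame character $\eta$, let $\mathcal K_\eta$ be the Kummer motive on $\Gm$, and put $G(\eta)=\Mc(\Gm,\psi\otimes\mathcal K_\eta)$. We have $\Mc(\mathbb A^1,\psi)=0$ and $\Mc(\Gm,\mathcal K_\eta)=0$. The usual substitutions for Gauss sums therefore give
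\begin{equation}\label{gauss}
G(\eta)\otimes G(\eta^{-1})\cong\one(-1)[-2],\qquad G(\eta^q)\cong G(\eta).
\end{equation}
The motive $h^1$ of a supersingular elliptic curve has endomorphism algebra $\mathrm{Mat}_2(\Ql)$. So it is of the form $\HH\oplus\HH$ with $\End(\HH)=\Ql$. We write $\HH^i$ for tensor powers.

\begin{lem}\label{half}
\begin{enumerate}
\item If $\eta^{q^i+1}=1$ for some $i\geq1$, then $G(\eta)\cong\HH$. In particular $\HH^2\cong\one(-1)[-2]$.
\item We have $\bigotimes_aG(\chi_a)\cong\bigotimes_aG(\chi_a^{-1})\cong\HH^{|A|}$.
\item Let $Y\subset\mathbb A^m$ be given by $\sum\xi_i^{q+1}=1$. For a nontrivial character $\eta$ of the scalars $\mu_{q+1}$, the motive $\Mc(Y)^\eta$ is a sum of copies of $\HH^{m-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The motive $G(\eta)$ is a summand of rank one in $h^1$ of the curve $y^q-y=x^{q^i+1}$. This curve is a quotient of a Hermitian curve, so its Jacobian is isogenous to a power of a supersingular elliptic curve. The second assertion follows from \eqref{gauss}.

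(2) By \eqref{chi} and \eqref{gauss}, $G(\chi_a)\otimes G(\chi_{\phi a})\cong\HH^2$. This handles the $\phi$-orbits of even length. In an orbit of odd length $i$ one factor is left over. Its character is killed by $q^i+1$, so (1) applies. The inverse characters also satisfy \eqref{chi}.

(3) By (1) and the K\"unneth formula, $\Mc(\mathbb A^m,\psi(\sum\xi_i^{q+1}))$ is a sum of copies of $\HH^m$. The cone $\sum\xi_i^{q+1}=0$ does not contribute to its $\eta$-part, since the action of $\mu_{q+1}$ on the cone extends to $\Gm$. The complement is $(\Gm\times Y)/\mu_{q+1}$. So the $\eta$-part is $\HH\otimes\Mc(Y)^\eta$.
\end{proof}

\subsection{Poisson summation}
Define $\Gamma^d\to B\times B$ as follows. It lies over the pairs with $\deg E'-\deg E=d$. It classifies maps
$$t:E'\longrightarrow E\otimes\omega_X(S)$$
that vanish on the trivial eigenspace of the fiber at each point of $S_2$ and have all residues $t_a:E'_a\to E_a$ nonzero, together with $e$-th roots $\rho'_a\to\rho_a$ of the $t_a$. The group $\Lambda$ acts on these roots by inverse scaling.

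\begin{prop}\label{poisson}
On every quasi-compact open substack of $B\times B$, we have
$$[\Hk^d]^\chi\cong\HH^{\,2md-mN-(m-1)|S_2|}\otimes[\Gamma^d]^\chi.$$
\end{prop}
\begin{proof}
A map $f:E\to E'$ with all $f_a\neq0$ is an isomorphism at $S_1$, so it is injective. Thus $[\Hk^d]^\chi$ is the integral over $\Hom(E,E')$ of a product of Kummer motives $\mathcal K_a(f_a)$, extended by zero. Here integration means direct image with compact support, and $\mathcal K_a$ is defined by the root $\rho'_a\otimes\rho_a^{-1}$. Likewise $[\Gamma^d]^\chi$ is the integral of $\bigotimes\mathcal K_a^{-1}(t_a)$ over the maps $t$.

Let $\mathcal V$ be the direct image on $X$ of $\mathcal Hom(E,E')$. Choose a sufficiently large divisor $\Delta$ on $U$. Then $R\Gamma(\mathcal V)$ is represented by the complex of vector bundles $\partial:C^0\to C^1$, where $C^0=H^0(\mathcal V(\Delta))$ and $C^1=\mathcal V(\Delta)/\mathcal V$. Let $I$ be the integral of
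$$\psi\Big(\langle\partial f,y\rangle+\sum_at_af_a\Big)\otimes\bigotimes_a\mathcal K_a^{-1}(t_a)$$
over $f\in C^0$, $y\in(C^1)^\vee$ and $t_a\in\mathrm{Isom}(E'_a,E_a)$.

Integration over $y$ imposes $\partial f=0$. Integration over $t_a$ gives a Gauss motive times $\mathcal K_a(f_a)$, extended by zero. By Lemma \ref{half},
$$I\cong\HH^{\,2\operatorname{rk}C^1+|A|}\otimes[\Hk^d]^\chi.$$

If instead we integrate over $f$ first, we are left with the pairs $(y,(t_a))$ for which the linear form in $f$ vanishes. These lie in $H^1(X,\mathcal V')^\vee=H^0(X,\mathcal V'^\vee\otimes\omega_X)$, where $\mathcal V'\subset\mathcal V$ is the subsheaf on which all $f_a$ vanish. At a marked point with uniformizer $\varpi$, identify $\mathcal V$ with a hereditary order $\mathfrak A$. The dual of its radical under the trace form is $\varpi^{-1}\mathfrak A$. At $S_1$ the sheaf $\mathcal V'$ is the radical. At $S_2$ it also contains the endomorphisms of the trivial eigenspace. So $H^0(\mathcal V'^\vee\otimes\omega_X)$ is the space of maps $t:E'\to E\otimes\omega_X(S)$ that vanish on the trivial eigenspaces at $S_2$, and the $t_a$ are the residues. Hence
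$$I\cong\HH^{\,2\operatorname{rk}C^0}\otimes[\Gamma^d]^\chi.$$
By Riemann--Roch,
$$\operatorname{rk}C^0-\operatorname{rk}C^1=md+m^2(1-g)-\tfrac12m(m-1)|S_1|-(m-1)|S_2|.$$
Twice this number, minus $|A|$, is the stated exponent.
\end{proof}

\subsection{Proof of Theorem \ref{determinant}}
A map $t$ in $\Gamma^d$ is injective, because it is an isomorphism at $S_1$. The condition at $S_2$ says that it restricts to a map
\begin{equation}\label{tflat}
t:E'^{\,0}\longrightarrow E^1\otimes\omega_X(S_1).
\end{equation}
The degree of the target exceeds that of the source by $N-d$. So $\Gamma^d$ is empty for $d>N$. By \eqref{wedge} and Proposition \ref{poisson}, $\wedge^{N+1}V=0$.

For $d=N$ the map \eqref{tflat} is an isomorphism. Conversely, every such isomorphism extends to a map $E'\to E\otimes\omega_X(S)$ that vanishes on the trivial eigenspaces. For $p\in S_2$, let $W_p$ be the fiber of $E^1$ at $p$. Then $E_a$ is a quotient line of $W_p$, the isomorphism \eqref{tflat} makes $E'_a$ a line in $W_p$, and $t_a$ is the composite $E'_a\to W_p\to E_a$.

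Let $B^\flat$ be the analogue of $B$ for $\mathcal X^\flat$. Through $E\mapsto E^1$, the stack $B$ is the product over $B^\flat$ of the stacks $[(W_p^\vee\setminus0)/\Gm]$, where $\Gm$ acts with weight $e$. Through $E'\mapsto E'^{\,0}\otimes\omega_X(S_1)^{-1}$, it is the product of the stacks $[(W_p\setminus0)/\Gm]$. Adding the origins does not change the $\chi$-parts of the categories of motives, because the stabilizer of the origin is connected. Up to Gauss motives, $[\Gamma^N]^\chi$ is the $\chi$-part of the kernel of the Fourier transform in the spaces $W_p$. By Fourier inversion, convolution with it is an equivalence on $\chi$-parts.

The dimension $\delta=\ev_+\circ\coev_+$ is defined by a cycle of top dimension on $Z_{\emptyset,\emptyset}=\Lambda\times B$. So it acts on $\one_\chi$ as a locally constant function on $B$. The partial trace of the antisymmetrizer on $N+1$ letters is $(\delta-N)/(N+1)$ times the antisymmetrizer on $N$ letters. Hence $\delta-N$ annihilates $\wedge^NV$. Let $B'$ be the locus where $\delta\neq N$. By Proposition \ref{poisson}, $(\one_\chi|_{B'})\star[\Gamma^N]^\chi=0$. Thus $\one_\chi|_{B'}=0$, which means that $\dim V=N$.

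It remains to restrict $\Gamma^N$ to $E'=\phi E$. We have $(\phi E)^0=\phi(E^1)$. So \eqref{tflat} makes $E^1$ a fixed point of the Frobenius map $G\mapsto\phi(G)\otimes\omega_X(S_1)^{-1}$ of $B^\flat$. These fixed points, the Hermitian bundles, form a discrete Deligne--Mumford stack. Over one of them, the remaining data at $p\in S_2$ are a covector $\xi:W_p\to\rho_a^e$ and a root $r:\rho_a^{-q}\to\rho_a$ of $t_a$. By Lang's theorem there are coordinates in which $t_a=\sum\xi_i^{q+1}$. These data form the stack
$$\Big[\Big\{(\xi,r):r^e=\textstyle\sum\xi_i^{q+1}\neq0\Big\}\Big/\Gm\Big]\cong[Y/\mu_{q+1}],$$
where $\Gm$ acts with weights $(e,q+1)$ and we normalize $r=1$. After this normalization $\mu_e$ acts through the scalars $\mu_{q+1}$. By Lemma \ref{half}(3), the $\chi_a$-part of the motive is a sum of copies of $\HH^{m-1}$.

Take a quasi-compact open substack of $B^\flat$. It contains finitely many Hermitian bundles. The part of $\Tr([\Gamma^N]^\chi)$ over it is therefore a finite sum of copies of $\HH^{(m-1)|S_2|}$. By Proposition \ref{poisson}, the corresponding part of $\Tr([\Hk^N]^\chi)$ is a finite sum of copies of $\HH^{mN}=\one(-hN)[-2hN]$. By \eqref{wedge}, $\Tr(\wedge^NV)$ is a filtered colimit of finite sums of copies of $\one$. So it has the form $\mathcal A\otimes\one$. \qed

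\section{Computation of the arithmetic-geometric side}\label{geom}
In this section we prove part (1) of Theorem \ref{motivic}. We first turn the partial Frobenius into a bilinear form on $V$. Then \eqref{key} reduces to an identity of matrices.

\subsection{Partial Frobenius}
For $W,W'\in\mathcal O$, the substitution $E_2=\phi E_0$ gives a natural rotation isomorphism
$$\Tr(W'\star W)=\int_{E_1,E_2}W'(E_1,E_2)\,W(E_2,\phi E_1)\xrightarrow{\ \sim\ }\Tr(\phi^*W\star W').$$
Composing it with the braiding, we obtain
$$\pf_W:\Tr(W\star W')\xrightarrow{\ \sim\ }\Tr(\phi^*W\star W'),$$
natural in $W$ and $W'$. Using the braiding, we can apply $\pf$ to any factor of a product. Rotating a product is the same as rotating its factors in turn, so $\pf_{W_1\star W_2}=\pf_{W_1}\pf_{W_2}$. Naturality for $c:W_1\star W_2\to W_2\star W_1$ then shows that the maps $\pf$ on different factors commute.

Let $\mathcal T$ have the same objects as $\mathcal O$. Its morphisms $W_1\to W_2$ are the natural transformations $\Tr(W_1\star-)\to\Tr(W_2\star-)$ generated by the morphisms of $\mathcal O$ and by the maps $\pf^{\pm1}$ on letters. Generators acting on disjoint sets of letters commute. Hence $\mathcal T$ is a rigid symmetric monoidal category. We add direct sums and summands to it. Then $\Tr$ is a functor $\mathcal T\to\DM(\kb)$. We do not need this functor to be monoidal.

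In $\mathcal T$ we have isomorphisms $\pf:V_\pm\to V_\mp$. Put
$$u=\pf^2:V\to V,\qquad b=\ev_-\circ(\pf\otimes1):V\otimes V\to\one.$$
Then $\Tr(u)=q^{-m}\Phi^*$, as in the introduction, and $b$ is nondegenerate. Naturality of $\pf$ for $\ev_-$ gives $\ev_+\circ(\pf\otimes\pf)=\ev_-$. Together with \eqref{sign}, this gives
\begin{equation}\label{asym}
b\circ(1\otimes u)=b\circ c.
\end{equation}

\subsection{Pfaffians}
Let $\mathcal B=\End_{\mathcal T}(\one)$. We have $\dim V=N$ and $\wedge^{N+1}V=0$ by Theorem \ref{determinant}. By the first and second fundamental theorems of invariant theory, there is a tensor functor $\mathrm{Rep}(\GL_N)\to\mathcal T$ that sends the standard representation to $V$. Let $\mathcal Y$ be the affine $\GL_N$-variety of nondegenerate bilinear forms. The form $b$ and its inverse define an algebra homomorphism from the image of the coordinate ring of $\mathcal Y$ to $\one$. So every equivariant polynomial map $\mathcal Y\to\Hom(W_1,W_2)$ defines a morphism in $\mathcal T$, compatibly with composition. We may therefore treat $b$ as an invertible $N\times N$ matrix.

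By \eqref{asym}, $u=b^{-1}b^{\mathsf T}$. Put
$$\LL(t)=\det(1-tu),\qquad\omega=b-b^{\mathsf T},\qquad\text{so that}\quad1-u=b^{-1}\omega.$$
The matrix $\omega$ is skew of odd size. Hence $\LL(1)=0$, and $\det(t-u)=(t-1)P_0(t)$. Let $v$ be the column of signed Pfaffians of size $N-1$ of $\omega$. It satisfies $\omega v=0$ and $\operatorname{adj}(\omega)=vv^{\mathsf T}$. Define the equivariant maps
$$\alpha=v:\wedge^NV\to V,\qquad\beta=\frac{v^{\mathsf T}b}{\det b}:V\to\wedge^NV.$$
Then $(1-u)\alpha=b^{-1}\omega v=0$. By the Cayley--Hamilton theorem $\operatorname{adj}(1-u)=P_0(u)$, so
$$\alpha\beta=\operatorname{adj}(\omega)\operatorname{adj}(b^{-1})=\operatorname{adj}(1-u)=P_0(u).$$
Finally,
$$\beta\alpha=\tr\operatorname{adj}(1-u)=\frac{d}{dt}\Big|_{t=1}\det(t-u)=R.$$
Apply $\Tr$ and use $\Tr(\wedge^NV)\cong\mathcal A\otimes\one$. This proves part (1) of Theorem \ref{motivic}. \qed

\subsection{Proof of Corollary \ref{kill}}
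Under $(*)$ we have $\Hom(\one,\mathbf M)=\CH^h(M)^\chi$. For the motive $\mathcal A\otimes\one$, both $\Hom(\one,-)$ and the realization equal $\mathcal A$. So $\beta$ factors through the cycle class map. If $z$ is a cycle or a cohomology class with $uz=z$, then \eqref{key} gives
$$Rz=\alpha(\beta z).$$
If $z$ is a cycle with zero class, then $\beta z=0$, and so $Rz=0$. If $z$ is a cohomology class, then $Rz$ is the class of the $u$-invariant cycle $\alpha(\beta z)$. Every cycle on $M_K$ extends to a $u$-invariant cycle on $M$. The operator $R$ preserves the leg, so it commutes with restriction to the generic fiber. The corollary now follows from \S\ref{generic}; that $R$ is a Hecke correspondence is proved in the next section. \qed

\section{Computation of the analytic side}\label{analytic}
This section identifies $\LL(t)$ with the standard $L$-series and finishes the proof of Theorem \ref{main}. Since
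\begin{equation}\label{newton}
\LL(t)=\exp\Big(-\sum_{n\geq1}\tr(u^n)\frac{t^n}n\Big),
\end{equation}
we must compute the action of the categorical traces $\tr(u^n)\in\mathcal B$. The computation is a version of V.~Lafforgue's comparison of his operators with Hecke operators \cite[Proposition 6.2]{Laf}.

\subsection{Traces as Hecke correspondences}
Fix $n\geq1$. Let $w=(+-)^n$ and $\Sigma=S\cup X(\mathbb F_{q^{2n}})$. Let $z:V_{\bar w}\to V_w$ move the last letter to the front, using the braiding $s$. For $x\in X(\mathbb F_{q^{2n}})$ and an isogeny $\gamma$, consider the chains of type $w$ that compose to $\gamma$ and whose legs run cyclically through the Frobenius translates of $x$. The pullback by $\phi$, without normalization, followed by $z$, acts on the $\chi$-part of their cohomology. Let $\tau_{n,x}(\gamma)$ be its alternating trace. In other words, $\tau_{n,x}$ is the Frobenius trace function of a convolution of $2n$ $\ell$-adic Hecke kernels, with its cyclic Weil structure.

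\begin{prop}\label{ST}
The action of $\tr(u^n)$ on $\mathbf M$ is given by a correspondence that preserves the leg. Over $X\setminus\Sigma$, it is the Hecke correspondence
$$-q^{-mn}\sum_{x\in X(\mathbb F_{q^{2n}})}\tau_{n,x}.$$
\end{prop}
\begin{proof}
In a symmetric monoidal category, the trace of a composite of $2n$ maps is the trace of their tensor product followed by a cyclic permutation. For the braiding $c$ this permutation is $-z$. Let $W=V_w$ and $\overline W=V_{\bar w}$. By \eqref{sign}, the action of $-q^{mn}\tr(u^n)$ is the composite
\begin{multline*}
\Tr(V)\xrightarrow{\coev}\Tr(W^\vee\star W\star V)\xrightarrow{s}\Tr(W^\vee\star V\star W)\\
\longrightarrow\Tr(\overline W\star W^\vee\star V)\xrightarrow{z}\Tr(W\star W^\vee\star V)\xrightarrow{\ev}\Tr(V).
\end{multline*}
The middle arrow is pullback along the rotation of chains, without normalization. Each term is a summand of the motive of a smooth Deligne--Mumford stack of shtukas, as in Lemma \ref{smooth}. Each arrow is a correspondence that preserves the leg of $V$. So the composite is computed by refined intersection.

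Follow these correspondences from the right. Start with a shtuka $(E,f)$ and a chain $\kappa$ of type $w$ from $E$ to some $E'$.
\begin{itemize}
\item The correspondence $\ev$ gives the point $(\kappa,\kappa^{-1},f)$.
\item The cycle $z$ replaces the first chain by a chain $\kappa'$ of type $\bar w$ with the same composite.
\item Rotation gives $(\kappa^{-1},f,\phi\kappa')$.
\item The braiding moves $\phi\kappa'$ past $f$, and $\coev$ requires the resulting chain to be $\kappa$.
\end{itemize}
In particular, Frobenius permutes the legs of $\kappa$ cyclically, so they lie in $\Sigma$. Suppose now that the leg of $f$ lies outside $\Sigma$. Then moving past $f$ is just transport by the isomorphism $f$ near $\Sigma$, and the composite of $\kappa$ is an isogeny $\gamma$. So we obtain a cycle of top dimension on a stack of isogenies with bounded poles. This is a Hecke correspondence.

By the description above, its value at $\gamma$ is the part over $\gamma$ of the intersection number of $z$ with the graph of $\phi$. The intersection is taken in the product of the smooth stacks of chains of types $w$ and $\bar w$ that start at $E$. These stacks map properly to the Beilinson--Drinfeld Grassmannian, which records the legs and the composite, and $z$ is a correspondence over it. Lefschetz--Verdier local terms commute with proper direct image. At a fixed point of a Frobenius map, the local term is the trace on the stalk, because Frobenius is contracting there. See \cite[Proposition 1.2.5 and Theorem 2.1.3]{Var}; we apply these results on coarse spaces. The value is therefore $\sum_x\tau_{n,x}(\gamma)$.
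\end{proof}

\subsection{The Euler product}
Convolution of Weil complexes corresponds to convolution of their trace functions. Because of the braiding, the $\tau_{n,x}$ therefore commute with each other. We examine the three kinds of points.

Let $x\in U$, and let $v$ be the place of $K$ below $x$. Then $\tau_{n,x}$ is spherical. Under the geometric Satake equivalence, the complex that defines it corresponds to the tensor induction of the standard representation. By the compatibility with the classical Satake transform for unramified groups \cite[\S5.6]{Zhu}, the eigenvalue of $\tau_{n,x}$ is a constant times $\sum_i\alpha_i^{n/\deg v}$. Here the $\alpha_i$ are the Satake parameters of the base change at $v$, and the degree is taken over $k'$. Depending on conventions, $v$ may be replaced by its conjugate, which does not affect the sum over $x$. To find the constant, evaluate on the trivial representation. The sum of the values of $\tau_{n,x}$ is the trace of $\Fr^{2n}$ on $H^*(\mathbb P^{m-1})$, namely $1+q^{2n}+\dots+q^{2n(m-1)}$. So the constant is $q^{n(m-1)}$. By \eqref{newton} and Proposition \ref{ST}, the points of $U$ contribute to $\LL(t)$ the factor
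$$\prod_v\prod_i\big(1-\alpha_i(t/q)^{\deg v}\big)^{-1}=\LL^S(t).$$

For $x\in S_1$ we have $\tau_{n,x}=0$ by \eqref{clean}.

For $p\in S_2$ put
$$D_p(t)=\exp\Big(-\sum_{n\geq1}\tau_{n,p}\frac{(q^{-m}t)^n}n\Big).$$
Let $\sigma_p$ be the $\chi$-part of the $\ell$-adic kernel of upward modifications at $p$. Up to a scalar, the coefficient of $t^d$ in $D_p(t)$ is
$$\sum_{\theta\in\mathfrak S_d}\operatorname{sgn}(\theta)\prod_{\text{cycles $C$ of }\theta}\tau_{|C|,p}.$$
The product over the cycles of $\theta$ is the trace function of $\sigma_p^{\star d}\star\phi^*\sigma_p^{\star d}$, for the Weil structure that exchanges the two halves and applies $\theta$, through $s$, to the first. So the sum vanishes if the sign-isotypic part of $\sigma_p^{\star d}$ vanishes. By the description of $\nu$ before \eqref{wedge}, this part is the restriction to an open subset of the Satake sheaf of $\wedge^d$ of the standard representation of $\GL_m$. It vanishes for $d>m$. Hence $D_p(t)$ is a polynomial.

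Let $\TT^+$ be the algebra generated by $\TT$ and the $\tau_{n,p}$ for $p\in S_2$, acting on the $\chi$-part of the motive of the generic fiber over $\kb(X)$. It is commutative, since correspondences at different places commute. With $D(t)=\prod_{p\in S_2}D_p(t)$ we have
\begin{equation}\label{euler}
\LL(t)D(t)=\LL^S(t)\quad\text{in }\TT^+[[t]].
\end{equation}
This proves part (2) of Theorem \ref{motivic}. \qed

\subsection{Proof of Theorem \ref{main}}
The local factors of a unitary cuspidal representation have neither zeros nor poles at $s=1/2$ \cite{JS}. So $L^S(s,\Pi)$ vanishes to order at most one at $t=1$. Let $\mathfrak n$ be a prime ideal of $\TT^+$ that contains $\mathfrak m_\Pi$. By \eqref{euler}, the polynomial $\LL(t)$ modulo $\mathfrak n$ divides $L^S(s,\Pi)$. Since $\LL(1)=0$, we get $R=-\LL'(1)\notin\mathfrak n$. Hence $R$ is a unit in $\TT^+/\mathfrak m_\Pi^i\TT^+$ for every $i$. As $R$ commutes with $u$, it acts bijectively on $\CH^h(M_K)^\chi_\Pi$, on $H^1(X_\kb,j_*H_\Pi)$ and on $\Sel(H_\Pi)$.

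By Corollary \ref{kill}, $\AJ$ is injective on $\CH^h(M_K)^\chi_\Pi$. Let $y\in\Sel(H_\Pi)$, killed by $\mathfrak m_\Pi^i$. By the same corollary, $Ry=\AJ(z)$ for some $z\in\CH^h(M_K)^\chi$. Then $\mathfrak m_\Pi^iz$ lies in the kernel of $\AJ$, so $\mathfrak m_\Pi^iRz=0$. Thus $Rz$ belongs to the $\Pi$-part, and it maps to $R^2y$. This proves that $\AJ$ is bijective on $\Pi$-parts.

Finally, \eqref{key} gives $(u-1)P_0(u)=0$. Consider the generalized eigenspace of $u$ for the eigenvalue $1$ in $H^1(X_\kb,j_*H_\Pi)$. On it, $P_0(u)$ is the sum of $R$ and a commuting nilpotent operator, so it is invertible. Hence $u=1$ on this space, and the space is $\Sel(H_\Pi)$. By \S\ref{generic}, its dimension is $\operatorname{ord}_{s=0}L(H_\Pi,s)$. This completes the proof of Conjecture \ref{BB} in analytic rank at most one. \qed

\end{document}
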